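\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\cH{\mathcal H}\def\cJ{\mathcal J}\def\cK{\mathcal K}\def\cL{\mathcal L}
\def\cM{\mathcal M}\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cU{\mathcal U}
\def\LL{\mathbb L}\def\PP{\mathbb P}\def\ZZ{\mathbb Z}\def\Gm{\mathbb G_m}
\def\fg{\mathfrak g}\def\fb{\mathfrak b}\def\fn{\mathfrak n}\def\fE{\mathfrak E}
\def\dG{G^\vee}\def\dB{B^\vee}\def\dN{N^\vee}\def\dT{T^\vee}
\def\tdN{\widetilde{\mathcal N}^\vee}\def\upH{\mathrm H}
\def\Bun{\mathrm{Bun}}\def\Loc{\mathrm{Loc}}\def\Pic{\mathrm{Pic}}
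\def\Sh{\mathit{Sh}}\def\Coh{\mathrm{Coh}}\def\QCoh{\mathrm{QCoh}}
\def\IndCoh{\mathrm{IndCoh}}\def\Perf{\mathrm{Perf}}\def\Sym{\mathrm{Sym}}
\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}\def\Ext{\mathrm{Ext}}
\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}\def\Wh{\mathrm{Wh}}
\def\AL{\mathrm{AL}}\def\Avg{\mathrm{Avg}}\def\CT{\mathrm{CT}}
\def\Eis{\mathrm{Eis}}\def\Four{\mathrm{Four}}\def\Kos{\mathrm{Kos}}
\def\ev{\mathrm{ev}}\def\add{\mathrm{add}}\def\id{\mathrm{id}}
\def\tr{\operatorname{tr}}\def\vn{\varnothing}

\title[Geometric Langlands in rank one over punctured curves]{Betti geometric Langlands for $\SL(2)$, $\PGL(2)$\\ over every punctured curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Betti geometric Langlands equivalence with Iwahori level structure for $\PGL(2)$ and $\SL(2)$, in every genus and for any number of ramification points.
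\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $X$ be a connected smooth projective complex curve of genus $g$. Let $S\subset X$ be a set of $n\geq 1$ points, and put $X^\circ=X\setminus S$. Fix a coefficient field $k$ of characteristic zero.

Write $\Bun_G(X,S)$ for the stack of $G$-bundles on $X$ with Borel reductions at $S$. The automorphic category $\Sh_\cN(\Bun_G(X,S))$ consists of all complexes of sheaves whose singular support lies in the global nilpotent cone.

Write $\Loc_{\dG}(X,S)$ for the derived stack of $\dG$-local systems on $X^\circ$ with unipotent monodromy and an invariant Borel reduction around each point of $S$. The spectral category $\IndCoh_\cN(\Loc_{\dG}(X,S))$ consists of ind-coherent complexes with nilpotent singular support \cite{AG}.

\begin{theorem}\label{main}
For every $X$ and $S$ there are equivalences
\begin{align}
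\IndCoh_\cN(\Loc_{\SL(2)}(X,S))&\simeq \Sh_\cN(\Bun_{\PGL(2)}(X,S)),\label{eq1}\\
\IndCoh_\cN(\Loc_{\PGL(2)}(X,S))&\simeq \Sh_\cN(\Bun_{\SL(2)}(X,S)).\label{eq2}
\end{align}
Both are linear over $\Perf(\Loc_{\dG}(X,S))$, so they respect the spherical Hecke operators on $X^\circ$ and the Wakimoto operators at $S$.

The equivalence \eqref{eq1} takes the structure sheaf to the Whittaker sheaf. Up to a shift and a twist, it takes the structure sheaf of $\Loc_{\dB}(X,S)$ to the Eisenstein series of the universal local system on a component of $\Bun_T(X)$.
\end{theorem}

\begin{remark}
Nadler and Yun \cite{NY1} treat $(g,n)=(0,3)$. They state their theorem for coherent and constructible complexes, and record the form above in \cite[\S1.1]{NY1}. For general $(g,n)$ the equivalence is conjectured in \cite[\S1.3]{NY1} and \cite[Conjecture 4.12]{BN}.
\end{remark}

\begin{remark}
The conjecture is made for all reductive groups, and we do not prove it in higher rank. We also do not treat non-unipotent monodromy, or equivariance for the whole affine Hecke category.
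\end{remark}

\subsection{Sketch of proof}

The argument of \cite{NY1} rests on a list of all parabolic bundles, which is unavailable once bundles have moduli. We start from the same functor but study it differently. The two main inputs are the spectral action \cite{NY2} and the unramified equivalence \cite{GLC}.

Acting on the Whittaker sheaf gives a functor $\Phi$ from $\QCoh(\Loc)$ to the automorphic category. Its right adjoint $\LL$ satisfies $\LL\Phi=\cA\otimes-$ for an algebra $\cA$ on $\Loc$. The main task is to show that $\cA=\cO$.

\subsubsection{Reducible local systems}
The unramified theorem gives $\cA=\cO$ along the locus where all local monodromies are trivial. Powers of a Wakimoto operator move an Eisenstein series off every finite type open substack. This makes Eisenstein series complete along that locus, and completeness spreads the equality to all reducible local systems.

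\subsubsection{Irreducible local systems}
Whittaker coefficients of large degree are computed by a smooth pullback with connected fibers, a Fourier transform, and a restriction to an open set. Perverse subsheaves can be lifted through each of these operations. It follows that $\cO\to\upH^0(\cA)$ is surjective on the irreducible locus. Comparison with the formal neighborhood of the trivial local system shows that it is injective. The negative cohomology of $\cA$ would produce self-extensions of a cuspidal eigensheaf in degrees above $2\dim\Bun$, and a Plancherel formula excludes these.

\subsubsection{Nilpotent singular support}
Completeness also shows that $\LL$ takes compact objects to coherent complexes. We identify the images of Eisenstein series by their semiorthogonality, and these images supply the rest of $\IndCoh_\cN$.

\subsection{Motivations and earlier work}

The pair of pants was proposed in \cite{NY1} as a building block, from which other curves should follow by gluing. A gluing functor was constructed in \cite{NY3}, where it is conjectured to be an equivalence. Theorem \ref{main} reaches the goal of that program in rank one without degenerating the curve.

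The case $S=\vn$ is now known for all $G$ \cite{GLC}, and $\PP^1$ with one or two punctures reduces to local equivalences such as \cite{B}. In the de Rham setting, Arinkin \cite{A} treated rank two connections on $\PP^1$ with four poles and generic residues. Nam \cite{Na} has proved the local equivalences that begin an Iwahori version of \cite{GLC}. Individual tamely ramified eigensheaves are constructed in \cite{H,U,F,O}. To our knowledge, the equivalence with $S\neq\vn$ was open for all $g\geq1$, and for $g=0$, $n\geq4$.

Several ideas below are borrowed. The Fourier transform is that of Drinfeld and Laumon \cite{D,La}. The algebra $\cA$ is the analogue of the one in \cite[IV]{GLC}. Exactness of the Whittaker functional was found in \cite{FR,NT}; we give a direct rank one proof. The relations of Wakimoto operators with Eisenstein series and with change of level come from \cite{NY1}. The Plancherel argument is a form of geometric Rankin--Selberg unfolding \cite{Ly}. Lemmas \ref{complete} and \ref{sod} are elementary cases of the ideas of \cite{AHR} and \cite{HL}.

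\subsection{Conventions}

Sheaves are complexes of $k$-vector spaces in the classical topology, with no finiteness assumed. Functors are derived, and $\Hom$ denotes a complex. A costalk is a $!$-pullback to a point.

Our constructions commute with extension of $k$, and our claims can be checked after such an extension. So we take $k$ algebraically closed, and enlarge it so that any given point of a spectral stack is a $k$-point. A quasi-coherent complex on one of our stacks is zero if all its fibers are zero.

Until Section \ref{s:sl2} we take $G=\PGL(2)$ and $\dG=\SL(2)$. The Lie algebras of $\dG\supset\dB\supset\dN$ are $\fg\supset\fb\supset\fn$.

\section{General constructions}

\subsection{Local systems}

Let $\tdN\to\cN^\vee$ be the Springer resolution of the unipotent cone. Its points are pairs $(u,\lambda)$ of a unipotent matrix and a fixed line. The stack $\Loc=\Loc_S$ is the quotient by $\dG$ of the derived subscheme
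\begin{equation}\label{rel}
\Big\{\prod_i[a_i,b_i]\prod_s u_s=1\Big\}\subset(\dG)^{2g}\times(\tdN)^S.
\end{equation}
It is quasi-smooth of virtual dimension $2m$, where $m=3g-3+n$. Its singular covectors at a point are the infinitesimal automorphisms $\xi\in\fg$ of that point, and $\cN$ is defined by $\det\xi=0$. In particular $\Loc$ is smooth at irreducible local systems.

Let $\cM=(\dG)^{2g+n-1}/\dG$ be the smooth stack of all local systems on $X^\circ$, and let $\mu:\Loc\to\cM$ be the projection. Write $V_x$ for the tautological rank two bundle at $x\in X^\circ$. Let $\Loc_B\subset\Loc$ be the closed substack of $\dB$-local systems.

Put $\cO_s(-1)=\lambda_s$. Since $\Loc$ is affine over $(\PP^1)^S/\dG$, products of the line bundles $\cO_s(j)$ generate $\Perf(\Loc)$. The matrix $u_s-1$ induces a map $N_s:\cO_s(1)\to\cO_s(-1)$. For $I\subset S$, let $\Delta_I$ be the derived zero locus of the $N_s$ with $s\in I$. It is a $(\PP^1)^I$-bundle over $\Loc_{S\setminus I}$.

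\subsection{Nilpotent sheaves}

A point of $\Bun=\Bun_S$ is a rank two bundle $E$ with lines $\ell_s\subset E_s$, up to twisting by line bundles. This stack is smooth of dimension $m$. Put $\cC=\cC_S=\Sh_\cN(\Bun)$.

The nilpotent cone is Lagrangian \cite{BKV}. So on each finite type chart, the objects of $\cC$ are weakly constructible for one fixed algebraic stratification. We use the following standard consequences \cite{KS,NY2}. The category $\cC$ is closed under limits and colimits, and its inclusion into all sheaves has a left adjoint $\mathsf P$. On $\cC$, $!$-pullbacks commute with colimits. A weakly constructible sheaf with zero costalks is zero. The perverse $t$-structure restricts to $\cC$, and its heart is closed under subquotients.

\subsection{Hecke modifications}

For $x\in X^\circ$, let $H_x$ be the self-adjoint Hecke functor given by modifications of length one at $x$, with the shift $[1]$. For $s\in S$, let $\AL_s$ be the Atkin--Lehner involution, and let $\pi_s:\Bun_S\to\Bun_{S\setminus s}$ forget $\ell_s$. We write $\AL_I$ and $\pi_I$ for the composites over $s\in I$.

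Let $T_{s!}$ and $T_{s*}$ be the mutually inverse functors that integrate over lines $\ell_s'\neq\ell_s$, with the shift $[1]$. With $\Avg_s=\pi_s^*\pi_{s*}[1]$, there are triangles
\[
\Avg_s\to T_{s*}\to\id,\qquad \id\to T_{s!}\to\Avg_s,
\]
and $T_{s!}\pi_s^!=\pi_s^![-1]$. The Wakimoto operator is $J_s=T_{s*}\AL_s$, with inverse $\AL_sT_{s!}$. All these functors and their right adjoints preserve nilpotent sheaves, so they commute with $\mathsf P$. Operators at distinct points commute.

\begin{theorem}[{\cite[\S6]{NY2}}]\label{action}
There is an action $\star$ of $\Perf(\Loc)$, and hence of $\QCoh(\Loc)$, on $\cC$ with the following properties.
\begin{enumerate}
\item The local system $V_{x_1}\otimes\dots\otimes V_{x_d}$ on $(X^\circ)^d$ acts by the family $H_{x_1}\cdots H_{x_d}$, compatibly with permutations.
\item The line bundle $\cO_s(1)$ acts by $J_s$. Up to a nonzero scalar, $N_s$ acts by $T_{s*}\AL_s\to\AL_s\to\AL_sT_{s!}$.
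\item The functors $\AL_s$, $\pi_{s!}$ and $\pi_s^!$ are $\Perf(\cM)$-linear.
\end{enumerate}
\end{theorem}

In (1), the Satake commutativity constraint is such that permutations of distinct points act geometrically, with no sign, on the unshifted Hecke kernel. In (2), the action is through the functor of \cite{AB}. That functor does not kill $N_s$, and the displayed map spans the maps between the two kernels. Part (3) holds because the action of $\Perf(\cM)$ is built from modifications on $X^\circ$ alone.

By (2) and the octahedral axiom there is a triangle
\begin{equation}\label{zero}
\pi_s^!\pi_{s!}\AL_sF\to\cO_{\Delta_s}(-1)\star F\to\AL_s\pi_s^!\pi_{s!}F[-1].
\end{equation}

\subsection{Supports}

Let $Z$ be closed in $\Loc$ or $\cM$, with open complement $j$. Let $F$ be an object of $\cC$ or a quasi-coherent complex. We say that $F$ is
\begin{itemize}
\item \emph{supported on} $Z$ if $j_*\cO\star F=0$;
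\item \emph{away from} $Z$ if $F=j_*\cO\star F$, or equivalently if a perfect complex with support $Z$ kills $F$;
\item \emph{complete along} $Z$ if $\Hom(F',F)=0$ for all $F'$ away from $Z$.
\end{itemize}
There are no maps from an object supported on $Z$ to one away from $Z$. Completeness is preserved by cones, limits, retracts, the action of perfect complexes, and right adjoints of linear functors. By Mayer--Vietoris, an object complete along two closed sets is complete along their intersection.

The reducible locus in $\cM$ is cut out by finitely many invariant functions. We write $\Kos$ for their Koszul complex.

\subsection{Whittaker sheaves}\label{s:wh}

For a line bundle $\cL$ on $X$, let $Y_\cL$ be the stack of extensions
\[
0\to\omega\otimes\cL^{-1}\to E\to\cO\to0.
\]
It is the quotient of $\upH^0(\cL)^*$ by the trivial action of $\upH^0(\omega\otimes\cL^{-1})$. As $\cL$ varies in the Picard \emph{stack}, we get $p:Y_d\to\Pic^d$.

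Define $q:Y_d\to\Bun$ by taking $\ell_s$ to be the fiber of the subbundle, and put $q_I=\AL_I\circ q$. Through $q_I$, the stack $Y_d$ classifies parabolic bundles with a line subbundle $L$ such that $\deg E-2\deg L=d-2g+2-|I|$, and $L_s\neq\ell_s$ exactly for $s\in I$.

For $x\in X$, pushout gives an $\mathbb A^1$-bundle $\alpha_x:Y_{\cL(x)}\to Y_\cL$. Consider the $\PP^1$-bundle over $Y_\cL$ of subsheaves $E'\subset E$ of colength one at $x$. It decomposes as follows.
\begin{itemize}
\item[(\dag)] The open locus where $E'$ does not contain the subbundle is $Y_{\cL(x)}$, and it projects to $Y_\cL$ by $\alpha_x$. The complement is a section, along which $E'$ is a twist of $\alpha_x(E)\in Y_{\cL(-x)}$.
\end{itemize}
For $x=s\in S$, the open locus gives
\begin{equation}\label{Jq}
J_s^{-1}q_!K=q_!\alpha_s^*K[1].
\end{equation}

An effective divisor $D$ of degree $d$ gives a linear function $\ev$ on $Y_{\cO(D)}$. Put
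\[
W_D=q_{S!}\,k_{\{\operatorname{Re}\ev\leq0\}}[d+1-g-m],\qquad c_D=\Hom(W_D,-).
\]
Write $W=W^S$ and $c$ for the case $D=0$. The $!$-pushforward of $k_{\{\operatorname{Re}z\leq0\}}$ to $\mathbb A^1/\Gm$ is $j_*k[-1]$, where $j$ is the open point. So $W$ is the Whittaker sheaf of \cite{NY1}.

\begin{lemma}\label{whit}
\begin{enumerate}
\item For $s\in S$, we have $\pi_{s!}W=0$ and $\pi_{s!}\AL_sW^S=W^{S\setminus s}[-1]$.
\item For $s\in S$, we have $W_{D+s}=T_{s!}\AL_sW_D$.
\item For $x\in X^\circ$ there is a triangle $W_{D+x}\to H_xW_D\to W_{D-x}$. The last term is read as zero if $x\notin D$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x\in D$, the function $\ev$ descends along $\alpha_x:Y_{\cO(D)}\to Y_{\cO(D-x)}$. If $x\notin D$, it is nonconstant on every fiber. In that case $\alpha_{x!}k_{\{\operatorname{Re}\ev\leq0\}}=0$, because a closed half-plane has no compactly supported cohomology.

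With (\dag), this proves (3). It also proves $\pi_{s!}W=0$, since $\pi_sq_S$ factors through $\alpha_s$. The other formula in (1) holds because $Y_\cO$ does not depend on $S$. Part (2) is \eqref{Jq}.
\end{proof}

\subsection{The functor}

Put $\Wh=\mathsf P(W)$. Up to shift, $c(F)$ is the cone of a map between two stalks of a $\Gm$-equivariant sheaf on $\upH^1(\omega)=\mathbb A^1$. So $c$ commutes with colimits on $\cC$, and $\Wh$ is compact. Hence
\[
\Phi:\QCoh(\Loc)\to\cC,\qquad \Phi(M)=M\star\Wh,
\]
has a continuous, $\QCoh(\Loc)$-linear right adjoint $\LL=\LL_S$. Put
\[
\LL'=\mu_*\LL,\qquad\cA=\cA_S=\LL(\Wh),\qquad\cK=\cK_S=\mathrm{Cone}(\cO\to\cA).
\]
Then $\Gamma\circ\LL=c$, the complex $\cA$ is a unital algebra, and $\LL\Phi=\cA\otimes-$. So the fiber of $\cK$ vanishes at any point where the fiber of $\cA$ is one-dimensional.

These definitions also make sense for $S=\vn$, and for $\SL(2)$.

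\begin{theorem}[\cite{GLC}]\label{glc}
For $S=\vn$ and $G=\PGL(2)$ or $\SL(2)$, the functor $\LL_\vn$ is the composite of an equivalence $\cC_\vn\simeq\IndCoh_\cN(\Loc_\vn)$ with the projection to $\QCoh(\Loc_\vn)$.
\end{theorem}

This is the Betti form of the theorem, with the half twist trivialized by a theta characteristic. We use three consequences: $\cC_\vn$ is compactly generated, $\LL_\vn$ takes compact objects to coherent complexes, and $\cK_\vn=0$.

\section{Automorphic side}

\subsection{Fourier transform}

For a complex vector bundle $Y$ of rank $r$, let
\[
\Four(K)=\mathrm{pr}_{2*}\mathcal Hom(k_{\{\operatorname{Re}\langle\,,\rangle\leq0\}},\mathrm{pr}_1^!K)
\]
be the Fourier--Sato transform \cite[\S\S3.7, 10.3]{KS}. It is an equivalence on conic sheaves and commutes with $!$-base change. The functor $\Four[-r]$ is $t$-exact on monodromic weakly constructible sheaves. On constructible ones it commutes with Verdier duality up to the antipode, so
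\begin{equation}\label{planch}
\Gamma(Y,K_1\otimes^!K_2)=\Gamma(Y^*,\Four K_1\otimes^!(-1)^*\Four K_2)[-2r].
\end{equation}
If $\Sigma$ is a linear subspace of a fiber of $Y^*$, integrating the kernel over $\Sigma$ gives
\begin{equation}\label{perp}
\Gamma(\Sigma,\Four(K)|^!_\Sigma)=\Gamma(\Sigma^\perp,K|^!_{\Sigma^\perp})[2\dim\Sigma].
\end{equation}

Call $d$ \emph{large} if $d\geq8g+n$. Then $Y_d\to\Pic^d$ is a vector bundle of rank $d+1-g$. The complement of the zero section in its dual is $\Sym^dX$.

\begin{lemma}\label{smooth}
For large $d$, the map $q_S:Y_d\to\Bun$ is smooth of relative dimension $d-m$, and its nonempty fibers are connected. The images of these maps cover $\Bun$.
\end{lemma}

\begin{proof}
Here $e=\deg E-2\deg L>6g$. So $\upH^1(\mathcal Hom(L,E/L))=0$, which gives smoothness. Riemann--Roch gives the dimension and the covering statement.

It also gives, for fixed $E$, a subbundle $L_1$ with $2\deg L_1-\deg E\geq-2g$. Then $\deg L_1-\deg L>2g$. Thus $L\to E/L_1$ is nonzero, and $\upH^1(L_1\otimes L^{-1})=0$. So the fiber over $E$ is open in an affine space bundle over a symmetric power of $X$.
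\end{proof}

For large $d$ and $F\in\cC$, put
\[
R_d(F)=\Four(q_S^!F)|_{\Sym^dX}[m+g-1-d].
\]
Its costalk at $D$ is $c_D(F)$, and the functor $R_d[-d]$ is $t$-exact.

Let $C_d(F)$ be the locally constant complex on $(X^\circ)^d$ with stalks
\[
c(H_{x_1}\cdots H_{x_d}F)=\Gamma(\cM,\LL'(F)\otimes V_{x_1}\otimes\dots\otimes V_{x_d}).
\]
The open inclusion in (\dag) exists in families. Iterating it gives a family of maps $W_{x_1+\dots+x_d}\to H_{x_1}\cdots H_{x_d}W$, and hence a map
\begin{equation}\label{cs}
C_d(F)[2d]\to\add^!R_d(F),\qquad\add:(X^\circ)^d\to\Sym^dX.
\end{equation}
Off the diagonals it is equivariant for permutations, and it is an isomorphism by Lemma \ref{whit}(3).

\begin{prop}\label{exact}
The functor $\LL':\cC\to\QCoh(\cM)$ is $t$-exact. If $F\in\cC$ is constructible and perverse, every $c_D(F)$ lies in degrees $\leq0$.
\end{prop}

\begin{proof}
By \eqref{cs}, $R_d(F)$ is locally constant on reduced divisors in $X^\circ$. So $F\mapsto\Gamma(\LL'(F)\otimes V_x^{\otimes d})$ is $t$-exact for large $d$. Every irreducible representation of $\dG$ is a summand of such a tensor power, which proves the first claim.

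Lemma \ref{whit}(3) gives triangles $c_{D-x}\to c_DH_x\to c_{D+x}$. By induction on the degree of $D\subset X^\circ$, all the functors $c_DH_{x_1}\cdots H_{x_j}$ are right $t$-exact. Finally $c_{D+s}=c_D\AL_sT_{s*}$, and $T_{s*}$ is right $t$-exact by Artin vanishing.
\end{proof}

\subsection{Multiplicity one}

\begin{prop}\label{surj}
The complex $\mu_*\cA$ lies in degrees $\leq0$, and $\cO_\cM\to\upH^0(\mu_*\cA)$ is surjective.
\end{prop}

\begin{proof}
Since $\Hom(\Wh,-)$ is $t$-exact, $\Wh$ lies in perverse degrees $\leq0$. This gives the first claim. Put $F={}^p\upH^0(\Wh)$, so that $\LL'(F)=\upH^0(\mu_*\cA)$. Let $M\subset\LL'(F)$ be the image of $\cO_\cM$.

Take $d$ large and even. The spaces $\Gamma(M\otimes V_{x_1}\otimes\dots\otimes V_{x_d})$ form a local subsystem of $C_d(F)$ that is stable under permutations. By \eqref{cs}, it defines a perverse subsheaf of $R_d(F)[-d]$ on the locus of reduced divisors in $X^\circ$.

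A perverse subsheaf $K'\subset j^*K$ on an open set always extends to a subsheaf of $K$, namely the kernel of $K\to{}^pj_*(j^*K/K')$. Extend ours to the whole dual of $Y_d$, and apply the inverse Fourier transform. We get a perverse subsheaf of $q_S^!F[m-d]$.

By Lemma \ref{smooth} and \cite[4.2.6.2]{BBD}, it is the pullback of a subsheaf of $F$ on the open image of $q_S$. Finiteness of stalks is not needed here. Indeed the subsheaf is locally a pullback by \cite[5.4.5]{KS}, and the germ that it defines on the base is locally constant along each fiber. Extending once more, we get $F'\subset F$ in $\cC$ with
\[
\Gamma(\LL'(F')\otimes V_x^{\otimes d})=\Gamma(M\otimes V_x^{\otimes d})\quad\text{inside }\Gamma(\LL'(F)\otimes V_x^{\otimes d}).
\]

The trivial representation is a summand of $V_x^{\otimes d}$, so $c(F')=\Gamma(M)$ contains the unit. This says that the canonical map $\Wh\to F$ factors through $F'$. Hence $F'=F$.

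So $\LL'(F)/M$ has no sections after tensoring with $V_x^{\otimes d}$, for all large even $d$. The same holds for odd $d$, because $H_x$ exchanges the two components of $\Bun$. Thus $M=\LL'(F)$.
\end{proof}

\subsection{Eisenstein series}\label{s:eis}

Let $\overline Y_e$ be Laumon's stack of parabolic bundles with a nonzero map $L\to E$, where $\deg E-2\deg L=e$. It is smooth, and $\rho:\overline Y_e\to\Bun$ is proper. Stratify it by the degree $a$ of the zero divisor, and by the set $I$ of points where the saturation of $L$ differs from $\ell_s$. The strata are
\begin{equation}\label{strata}
\Sym^aX\times Y_{e+2g-2+|I|-2a},
\end{equation}
and they map to $\Bun$ by $q_I$.

\begin{lemma}\label{ct}
\begin{enumerate}
\item For $F\in\cC$, the sheaf $\CT_d(F)=p_*q^!F$ on $\Pic^d$ is locally constant.
\item If $K$ is locally constant on $\Pic^d$, then $q_{I!}p^*K\in\cC$.
\end{enumerate}
\end{lemma}

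\begin{proof}
(1) Define $a_\pm:\Pic^d\times X^\circ\to\Pic^{d\pm1}$ by $a_\pm(\cL,x)=\cL(\pm x)$. By (\dag), the family $x\mapsto\CT_d(H_xF)$ is an extension of shifts of $a_+^!\CT_{d+1}F$ and $a_-^!\CT_{d-1}F$. The family is locally constant in $x$, so its singular covectors have the form $(\xi,0)$. Those of $a_\pm^!\CT_{d\pm1}F$ are $(\xi,\pm\xi(x))$, where $\xi\in\upH^0(\omega)$ is singular for $\CT_{d\pm1}F$.

Suppose $\xi\neq0$ is singular for $\CT_{d+1}F$, and choose $x$ with $\xi(x)\neq0$. Then $(\xi,\xi(x))$ is singular for exactly one term of a triangle, which is impossible.

(2) Work on a finite type open substack stable under the finite group generated by the $\AL_s$. There the sheaves vanish for $d\ll0$, so we may use induction on $d$. We may also assume $I=S$.

Then $Y_d$ is the open stratum of some $\overline Y_e$. The map $p$ extends to $\bar p$ on $\overline Y_e$ by the formula $\omega(S)\otimes\det E\otimes L^{-2}$. A singular covector of $\rho_!\bar p^*K$ pulls back to zero at some point of $\overline Y_e$, hence also on the stratum through that point. As a Higgs field it then kills $L$ and has image in the saturation of $L$, so it is nilpotent. The other strata \eqref{strata} contribute sheaves of the form $q_{I!}p^*K'$ with smaller $d$, which are nilpotent by induction.
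\end{proof}

Let $\cU_d$ be the universal local system on $\Pic^d$, meaning the locally constant complex that corepresents a stalk. The loop space of $\Pic^d$ is $\ZZ^{2g}\times S^1$. So $\cU_d$ lies in degrees $-1$ and $0$, and $\End(\cU_d)$ has cohomology $k[\ZZ^{2g}]\otimes\upH_*(S^1)$. Put
\[
Q_d=q_!p^*\cU_d\in\cC.
\]
Let $\fE$ be the thick subcategory generated by all the $\AL_IQ_d$.

\begin{prop}\label{eis}
\begin{enumerate}
\item We have $J_sQ_d\simeq Q_{d-1}[-1]$. The category $\fE$ consists of compact objects and is stable under $\Perf(\Loc)$.
\item We have $\End(Q_d)=\End(\cU_d)$, and $\Hom(Q_d,Q_{d'})=0$ for $d'<d$.
\item The object $Q_d$ is supported on $\Loc_B$.
\item Objects of $\fE$ are complete along $\Delta_S$.
\item If $K$ is locally constant and $F\in\fE$, then $\Hom(K,F)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The formula is \eqref{Jq}, and it lets us assume $d<-2$. Then $Y_\cL$ has one point, so $\Hom(Q_d,-)$ is a shifted costalk on $\cC$. Hence $Q_d$ is compact.

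The formula also gives $T_{s!}Q_d\simeq\AL_sQ_{d+1}[1]$. So $\fE$ contains $\Avg_sQ_d$, and $\Avg_s\AL_sQ_{d+1}$ is a shift of this object. Thus $\fE$ is stable under $\Avg_s$, hence under $J_s^{\pm1}$.

(2) For $d<-2$, the map $q$ is a locally closed embedding into a Harder--Narasimhan stratum. The sheaf $Q_{d'}$ lives on the closed set of strictly more unstable bundles.

(3) Transport along a path from $s$ to $s'$ gives a map $\cO_s(-1)\to\cO_{s'}(1)$. The common zero set of all these maps is $\Loc_B$. Each acts on $Q_d$ by a map $Q_d\to J_sJ_{s'}Q_d$, which is zero by (1) and (2).

(4) It suffices to prove completeness along each $\Delta_s$. Let $F'$ be away from $\Delta_s$, so that $N_s$ is invertible on $F'$. Then
\[
\Hom(F',Q_d)=\Hom(F',\varprojlim_jJ_s^{2j}Q_d).
\]
The limit is zero, since $Q_{d-2j}$ vanishes on any given finite type open substack for $j\gg0$. So $Q_d$ is complete. As a set, $\Delta_s$ is pulled back from $\cM$. Hence $\AL_I$ preserves completeness along it, by Theorem \ref{action}(3).

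(5) We may take $F=Q_d$. Since $K$ is the colimit of its truncations, we may assume that it lies in ordinary degrees $\leq0$. Then $J_s^jK$ is locally constant and lies in degrees $\leq-j$, whereas $J_s^jQ_d$ lies in degrees $\geq j-1$. So $\Hom(K,Q_d)$ lies in degrees $\geq2j-1$ for every $j$.
\end{proof}

\subsection{Cuspidal sheaves}

Call $F\in\cC$ \emph{cuspidal} if it is right orthogonal to $\fE$. Equivalently, $\CT_d(\AL_IF)=0$ for all $d$ and $I$. Cuspidal sheaves are stable under $\QCoh(\Loc)$. By Proposition \ref{eis}(3), every object away from the reducible locus is cuspidal.

Taking $d<-2$ shows that a cuspidal sheaf has zero costalks at all sufficiently unstable bundles. In particular, a locally constant cuspidal sheaf is zero.

\begin{prop}\label{kernel}
If $\LL(F)=0$, then $F$ is locally constant and supported on the reducible locus. If $F$ is cuspidal and $\Hom(M,\LL F)$ is finite-dimensional for all perfect $M$, then $F$ is constructible.
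\end{prop}

\begin{proof}
By Lemma \ref{whit}, $\AL_SW=\prod_sJ_s^{-1}W$ and $\AL_SW_{D+s}=J_s^{-1}\AL_SW_D$. With part (3) of that lemma, this puts every $\mathsf P(\AL_SW_D)$ in the thick subcategory generated by $\Phi(\Perf(\Loc))$.

So if $\LL(F)=0$, then $\Four(q^!F)$ is supported on the zero section for large $d$. Thus $q^!F=p^*\CT_d(F)$, and $F$ is locally constant by Lemmas \ref{smooth} and \ref{ct}. The localization of $F$ away from the reducible locus is also killed by $\LL$. It is therefore locally constant and cuspidal, hence zero.

Under the second hypothesis, the same reasoning shows that $\Four(q^!F)$ has finite-dimensional costalks. So $q^!F$ is constructible, and so is $F$.
\end{proof}

\begin{prop}\label{generate}
The objects supported on the reducible locus are generated under colimits by $\fE$. In particular, the compact ones lie in $\fE$.
\end{prop}

\begin{proof}
Let $F_0$ be cuspidal and supported on the reducible locus. We must show $F_0=0$. By Proposition \ref{kernel} it is enough to show $\LL(F_0)=0$. So let $M$ be perfect and let $\sigma$ be a reducible point of $\cM$ with unipotent local monodromy. The fiber of $\LL'(M\star F_0)$ at $\sigma$ is $c(F)$, where $F=\sigma_*k\star M\star F_0$. This $F$ is cuspidal, and $C_d(F)=\sigma^{\boxtimes d}\otimes c(F)$.

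A rank one subsystem $\chi\subset\sigma$ extends over $X$. So $\chi^{\boxtimes d}$ descends to a local system $\chi^{(d)}$ on $\Sym^dX^\circ$ that is pulled back along $b:\Sym^dX^\circ\to\Pic^d$. From \eqref{cs} we get a map
\[
\chi^{(d)}\otimes c(F)[2d]\to\add_!\,\chi^{\boxtimes d}\otimes c(F)[2d]\to R_d(F)
\]
on $\Sym^dX^\circ$. At a reduced divisor it is $d!$ times the inclusion of $\chi^{\otimes d}\otimes c(F)$ in $\sigma^{\otimes d}\otimes c(F)$. Therefore $c(F)=0$ will follow from $b_*R_d(F)=0$ for $d\gg0$.

The fiber of $b$ over $\cL$ is the complement in $\upH^0(\cL)$ of the subspaces $\upH^0(\cL(-s))$. By inclusion and exclusion, it suffices to show that \eqref{perp} vanishes for $K=q_S^!F$ and $\Sigma=\upH^0(\cL(-I))$, for each $I\subset S$. An extension in $\Sigma^\perp$ splits after pushout at the points of $I$. So its image under $q_S$ has underlying bundle $(\omega(S)\otimes\cL^{-1})\oplus\cO$. For $d\gg0$ the costalks of $F$ vanish there.
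\end{proof}

\subsection{A bound on extensions}

\begin{prop}\label{bound}
If $F\in\cC$ is constructible, perverse and cuspidal, then $\Ext^i(F,F)=0$ for $i>2m$.
\end{prop}

\begin{proof}
Put $F_1=\mathbb DF$, $F_2=F$ and $K=F_1\otimes^!F_2$, so that $\Hom(F,F)=\Gamma(\Bun,K)$. By cuspidality, $K$ is a $*$-extension from a finite type open substack. For $e\gg0$ of suitable parity, $\rho:\overline Y_e\to\Bun$ is smooth, projective and surjective over each component of that substack. There the top power of a relatively ample class splits the trace $\rho_*\rho^!K\to K$.

So it suffices to bound $\Gamma(\overline Y_e,\rho^!K)$. Finitely many strata \eqref{strata} contribute, each by $\upH_*(\Sym^aX)\otimes\Gamma(Y_d,q_I^!K)$. Homology lies in degrees $\leq0$. Replacing $F$ by $\AL_{S\setminus I}F$, we must show that $\Gamma(Y_d,q_S^!K)$ lies in degrees $\leq2m$ for every $d\in\ZZ$.

If a weakly constructible complex on a variety has costalks in degrees $\leq j$, its cohomology lies in degrees $\leq j$, as one sees on smooth strata. Apply this to the pushforward to the Picard variety. We are reduced to bounding $\Gamma(Y_\cL/\Gm,q_S^!K)$ for each $\cL$.

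Put $r=\dim\upH^0(\cL)$ and $h=\dim\upH^1(\cL)$, so that $r-h=d+1-g$. Let $K_i$ be the $!$-pullback of $F_i$ to $\upH^0(\cL)^*/\Gm$. This stack is an $\mathbb A^h$-bundle over $Y_\cL/\Gm$. By \eqref{planch} over $B\Gm$,
\[
\Gamma(Y_\cL/\Gm,q_S^!K)=\Gamma(\upH^0(\cL)/\Gm,\Four K_1\otimes^!\Four K_2)[-2r-2h].
\]
The costalk of $\Four K_2$ at the origin vanishes, by cuspidality. At a point $D$ of the projective space $|\cL|$, the costalk of $\Four K_i$ is $c_D(F_i)[r+h-m]$. By Proposition \ref{exact} it lies in degrees $\leq m-r-h$. So the right side lies in degrees $\leq2(m-r-h)+2r+2h=2m$.
\end{proof}

\section{Spectral side}

\subsection{Irreducibility}

For $\kappa=\pm1$, consider
\[
\cH^\kappa=\Big\{\tr\Big(\prod_i[a_i,b_i]\,u_1\cdots u_{n-1}\Big)=2\kappa\Big\}\subset(\dG)^{2g}\times(\cN^\vee)^{n-1}.
\]
The image of $\mu$ is $\cH^+/\dG$. The other sign is needed in Section \ref{s:sl2}.

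\begin{lemma}\label{irred}
If some point of $\cH^\kappa$ generates an irreducible subgroup of $\dG$, then $\cH^\kappa$ is an irreducible variety.
\end{lemma}

\begin{proof}
The hypothesis excludes $g=0$, $n\leq2$. For $\kappa=1$ it also excludes $(g,n)=(0,3)$ and $(1,1)$. We project the hypersurface $\cH^\kappa$ away from one factor. It suffices to show that the general fiber is irreducible, and that the whole factor occurs as a fiber only in codimension $\geq2$.

Suppose $n\geq2$. Write the product as $wu_{n-1}$, and project away from $u_{n-1}=1+N$. The equation is $\tr(wN)=2\kappa-\tr w$. In general $w$ is noncentral and the right side is nonzero, so the fiber is $\PP^1$ minus the eigenlines of $w$. The fiber is all of $\cN^\vee$ only if $w=\kappa$. This has codimension $\geq2$, as one sees by varying one $u_j$, or one pair $(a_i,b_i)$; the fibers of the commutator map have dimension $\leq4$.

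Suppose $n=1$. Write the product as $w[a,b]$, put $h=b^{-1}w$, and project away from $a$. The equation is $\tr(hb')=2\kappa$, where $b'=aba^{-1}$. For general $h$ and $b$, diagonalize $h$. The equation then fixes the diagonal entries of $b'$, and the other two entries have product
\[
-(\tr h-\kappa\tr b)^2/((\tr h)^2-4).
\]
In general this is nonzero, so $b'$ ranges over an irreducible conic. The map $a\mapsto b'$ is a torus bundle, so the fiber is irreducible. The fiber is all of $\dG$ only if $b$ or $h$ is central, which has codimension three.
\end{proof}

\subsection{Completeness}

Let $Z\subset\cM$ be the locus of reducible local systems with unipotent local monodromy. Let $Z_0\subset\cM$ be the locus where all local monodromies are trivial, with ideal $\cJ$. A semisimple point of $Z$ is a sum of characters, so it lies in $Z_0$.

\begin{lemma}\label{complete}
Let $M\in\QCoh(\cM)$ be supported on $Z$. Then $M$ is coherent if and only if it is complete along $Z_0$ and $M\otimes\cO/\cJ$ is coherent.
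\end{lemma}

\begin{proof}
Let $M$ be coherent. Since $\cM$ is smooth, $M\otimes\cO/\cJ$ is coherent. For completeness we may assume that $M$ is a sheaf. Let $R$ be the coordinate ring of its support in $(\dG)^{2g+n-1}$. Invariant elements of $\cJ R$ vanish on all closed orbits, so they are nilpotent. Hence the finitely generated algebra $\bigoplus_j(\cJ^jR)^{\dG}$ vanishes in high degrees. So does the finitely generated module $\bigoplus_j(V'\otimes\cJ^jM)^{\dG}$, for each representation $V'$. Thus $M=\varprojlim M/\cJ^jM$ in $\QCoh(\cM)$, and $M$ is complete.

Conversely, a complete $M$ equals $\varprojlim M\otimes\cO/\cJ^j$. Suppose $M\otimes\cO/\cJ$ lies in degrees $\leq a$. Then so do the fibers of the maps in this tower, and hence so does $M$.

Choose a map $V'\otimes\cO[-a]\to M$ that is surjective on $\upH^a$ modulo $\cJ$. Since $M$ is supported on $Z$, it factors through $V'\otimes K[-a]$, where $K$ is the Koszul complex on high powers of invariant functions cutting out $Z$. By the first part, the cone of $V'\otimes K[-a]\to M$ satisfies the same hypotheses as $M$, with $a-1$ in place of $a$. Repeating this, we see that $M$ has coherent cohomology sheaves.

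Its fibers along $Z_0$ are bounded, so $M$ is perfect near $Z_0$. It is zero off $Z$. The locus where it is perfect is thus an invariant open set containing all closed orbits, so it is everything.
\end{proof}

\subsection{Spectral Eisenstein series}

Fix $s_0\in S$, and write $(w)$ for the twist by $\cO_{s_0}(w)$. The stack of $\dT$-local systems on $X$ is $Z_T\times B\dT$, where $Z_T=\Gm^{2g}\times\operatorname{Spec}k[\epsilon]$ and $\deg\epsilon=-1$. We have maps
\[
Z_T\xleftarrow{\ \tau\ }\Loc_B\xrightarrow{\ i\ }\Loc.
\]
For $M\in\Coh(Z_T)$, put $\Eis(M,w)=i_*\tau^*M(w)$.

\begin{lemma}\label{sod}
\begin{enumerate}
\item The complex $\Hom(\Eis(M,w),\Eis(M',w'))$ is zero for $w'>w$, and equals $\Hom(M,M')$ for $w'=w$.
\item A coherent complex supported on $\Loc_B$ has a finite increasing filtration, indexed by $w$, with graded pieces $\Eis(M_w,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
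We have $\Loc_B=Z_B/\dB$, where $Z_B\simeq Z_T\times\fn^{2g+n-1}$ equivariantly for $\dT$. Give $\cO(1)$ weight $1$. Then $\fn^*$ and $\fg/\fb$ have weight $2$. By \eqref{rel}, the normal complex of $i$ has terms $(\fg/\fb)^{2g+n-1}\to\fg/\fb$, so it has weight $2$.

(1) Filter $i^*i_*$ by symmetric powers of the shifted conormal complex. Compute sections on $\Loc_B$ as the weight zero part of $\fn$-cohomology. The complex so obtained contains $\Hom(M,M')$ in weight $w'-w$. All other terms involve $\fn^*$ or the normal complex, and have larger weight.

(2) By d\'evissage and (1), it suffices to show that the objects $\tau^*M(w)$ generate $\Coh(\Loc_B)$ under cones. The weights of $K\in\Coh(\Loc_B)$ are bounded below. The part $K_w$ of lowest weight is $\dN$-invariant and coherent over $Z_T$, so there is a map $\tau^*K_w(w)\to K$. The restriction of $K$ to $Z_T\subset Z_B$ has finitely many weights, and passing to the cone removes one. The process ends by the graded Nakayama lemma.
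\end{proof}

\begin{cor}\label{recognize}
Let $\cE$ be coherent and supported on $\Loc_B$. Suppose that $\Hom(\cE,\cE(j))=0$ for all $j>0$, that $\End(\cE)$ lies in degrees $\leq0$, and that $\upH^0\End(\cE)$ is a commutative domain. Then $\cE$ is a shift of some $i_*\cO(w)$.
\end{cor}

\begin{proof}
We first show that the $M_w$ have disjoint supports. Fix a character $\chi\in Z_T$. Tensor $\cE$ with a Koszul complex of invariant functions cutting out the local systems with semisimplification $\chi\oplus\chi^{-1}$. Let $\cE'$ be the summand lying over $\chi$. It still satisfies $\Hom(\cE',\cE'(j))=0$ for $j>0$.

Its graded piece $M'_w$ is nonzero exactly when $\chi$ is in the support of $M_w$. If $w_0\leq w_1$ are the extreme such indices, Lemma \ref{sod}(1) gives
\[
\Hom(\cE',\cE'(w_1-w_0))=\Hom(M'_{w_1},M'_{w_0}).
\]
This is nonzero, because the top cohomology of $M'_{w_1}$ maps nontrivially to the bottom cohomology of $M'_{w_0}$. So $w_0=w_1$.

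Thus $\cE$ is the direct sum of its graded pieces. Being indecomposable, it is a single $\Eis(M,w)$, and $\End(M)=\End(\cE)$. The degree two operator dual to $\epsilon$ acts on $M$ by zero, so $M$ is perfect. A minimal free complex of length $l$ has a nonzero endomorphism of degree $l$, so $M$ is a shifted vector bundle. Commutativity forces rank one, and line bundles on $Z_T$ are trivial.
\end{proof}

\begin{lemma}\label{specgen}
The category $\IndCoh_\cN(\Loc)$ is generated by $\Perf(\Loc)$ and the sheaves $i_*\cO(w)$, $w\in\ZZ$.
\end{lemma}

\begin{proof}
We use the following case of \cite[\S\S7.8, 8.4]{AG}. Let $f:Y'\to Y$ be a schematic proper map of quasi-smooth stacks. Then the pushforwards of objects with zero singular support generate $\IndCoh_\Lambda(Y)$, where $\Lambda$ consists of the singular covectors that pull back to zero at some point of $Y'$.

Take $Y'=\Loc\sqcup\Loc_B$. At a point of $\Loc_B$, pullback of covectors is the restriction $\fg\simeq\fg^*\to\fb^*$, whose kernel is $\fn$. Conversely, the kernel of a nonzero nilpotent automorphism $\xi$ is a rank one subsystem that agrees with every $\lambda_s$. So $\Lambda=\cN$.
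\end{proof}

\section{Langlands duality}

We first prove that $\cK_S=0$, by induction on $n$. The case $S=\vn$ is Theorem \ref{glc}, so we assume $\cK_{S'}=0$ for all $S'\subsetneq S$.

\subsection{Compatibility with changing level structure}

Let $I\subset S$ be nonempty, and let $\nu:\Loc_{S\setminus I}\to\cM$ be the natural map.

\begin{lemma}\label{level}
Let $F\in\cC_{S\setminus I}$ and $I'\subset I$. Then $\LL'(\AL_{I'}\pi_I^!F)$ is zero if $I'\neq I$, and is $\nu_*\LL_{S\setminus I}(F)[|I|]$ if $I'=I$.
\end{lemma}

\begin{proof}
The left adjoints are $\QCoh(\cM)$-linear functors out of $\QCoh(\cM)$, so they are determined by their values on $\cO$. These values are compared in Lemma \ref{whit}(1).
\end{proof}

\begin{prop}\label{old}
The fibers of $\cK$ vanish at all points of $\Delta_S$, and at all irreducible points where some $u_s=1$.
\end{prop}

\begin{proof}
Let $\sigma$ be the underlying local system, and let $I=\{s:u_s=1\}$. By \eqref{zero} and Lemma \ref{whit}(1),
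\[
\Phi(\cO_{\Delta_I}(-1,\dots,-1))=\pi_I^!\Wh^{S\setminus I}[-|I|].
\]
A further twist by $\cO_s(-1)$, for $s$ in a subset $I'\subset I$, applies $\AL_{I'}[-|I'|]$ to the right side. Now use Lemma \ref{level} and $\cA_{S\setminus I}=\cO$. For $\delta\in\{1,2\}^I$ we obtain
\[
\mu_*(\cA\otimes\cO_{\Delta_I}(-\delta))\simeq
\begin{cases}\nu_*\cO[-|I|]&\text{if }\delta=(2,\dots,2),\\0&\text{otherwise.}\end{cases}
\]
Near $\sigma$, the map $\nu$ is a closed embedding. By the projective bundle theorem, $\cA|_{\Delta_I}$ is there the pullback of a complex $\cB$ on $\Loc_{S\setminus I}$, and $\nu_*\cB\simeq\nu_*\cO$. It remains to show that the fiber of $\cB$ at $\sigma$ is one-dimensional.

If $\sigma$ is irreducible, then $\Loc_{S\setminus I}$ is classical near $\sigma$, so $\cB\simeq\cO$ there.

Suppose $I=S$. The derived fiber of $\nu$ over $\sigma$ is $(1\times_{\dG}1)^S=\operatorname{Spec}\Lambda$, where $\Lambda$ is the exterior algebra on $(\fg^*)^S$ placed in degree $-1$. The restriction $B$ of $\cB$ to this fiber is a $\Lambda$-module with the same graded dimension as $\Lambda$. So $\Ext^*_\Lambda(B,k)$ is finitely generated over $\Sym(\fg^S[-2])$.

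Choose any lines $\lambda_s$, with unipotent stabilizers $\dN_s$. Then $B$ is the pullback of $\cA$ along
\[
\operatorname{Spec}\Lambda\to\prod_s(1\times_{\dG}\dN_s)\to\Loc.
\]
So $B$ is induced from the exterior algebra on the annihilators of the lines $\mathrm{Lie}\,\dN_s$. Hence these lines act by zero on $\Ext^*_\Lambda(B,k)$. As the $\lambda_s$ vary, they span $\fg^S$. Therefore $\Ext^*_\Lambda(B,k)$ is finite-dimensional, and $B$ is perfect.

Let a minimal model of $B$ have generators in degrees from $a$ to $b$. Then $\upH^b(B)$ has the top generators as a basis, and dually $\upH^{a-3n}(B)\neq0$. Comparison with $\Lambda$ gives $a=b=0$ and a single generator.
\end{proof}

\subsection{Reducible local systems}

\begin{prop}\label{red}
The fibers of $\cK$ vanish at all reducible points.
\end{prop}

\begin{proof}
The object $\Kos\star\Wh$ is compact and supported on the reducible locus. So it lies in $\fE$, by Proposition \ref{generate}. By Proposition \ref{eis}(4), its image $\mu^*\Kos\otimes\cA$ under $\LL$ is complete along $\Delta_S$.

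For perfect $M$, the complex $\mu_*(\mu^*\Kos\otimes M)$ is coherent and supported on $Z$. It is complete along $Z_0$ by Lemma \ref{complete}. Hence $\mu^*\Kos$ is complete along $\Delta_S$.

So $\mu^*\Kos\otimes\cK$ is complete along $\Delta_S$. By Proposition \ref{old} it is also away from $\Delta_S$. Its identity map is therefore zero.
\end{proof}

\subsection{Irreducible local systems}

Let $U\subset\Loc$ be the remaining locus, where the local system is irreducible and all $u_s\neq1$. It is smooth of dimension $2m$.

\begin{prop}\label{new}
The restriction of $\cK$ to $U$ is zero.
\end{prop}

\begin{proof}
Assume $U\neq\vn$. Both $\mu_*\cO$ and $\mu_*\cA$ lie in degrees $\leq0$ and have coherent $\upH^0$. For the first this holds because $\cN^\vee$ has rational singularities, and for the second it is Proposition \ref{surj}.

By Proposition \ref{old}, $\mu_*\cK$ has zero fiber at the trivial local system. So the two sheaves $\upH^0$ agree on all its infinitesimal neighborhoods. Hence their supports agree near that point. By Lemma \ref{irred}, the support of $\upH^0(\mu_*\cA)$ is all of $\cH^+/\dG$.

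Fix $\sigma\in U$. Choose an invariant function $f$ with $f(\sigma)\neq0$ that vanishes on the complement of $U$. The locus $f\neq0$ in $\Loc$ is a $\mu_2$-gerbe over a smooth affine variety $\operatorname{Spec}R$. Let $A$ be the $R$-algebra of sections of $\cA$ there. It lies in degrees $\leq0$, and $\upH^0(A)$ is a quotient of $R$ with full support. So $\upH^0(A)=R$.

Consider the objects of $\cC$ that live on the same component as $W$ and on which $f$ is invertible. By Proposition \ref{kernel}, $c$ is conservative on them. So $c$ identifies them with $A$-modules, and it is $t$-exact. Let $F$ correspond to the residue field $k$ of $\sigma$. Then $F$ is perverse and cuspidal, and it is constructible by Proposition \ref{kernel}. Proposition \ref{bound} gives $\Ext^i_A(k,k)=0$ for $i>2m$.

Put $A_\sigma=A\otimes_Rk$. Resolving $k$ over $R$ by the Koszul complex, we find
\[
\Ext^*_A(k,k)\simeq\Ext^*_R(k,k)\otimes\Ext^*_A(R,k)\simeq\Ext^*_R(k,k)\otimes\Ext^*_{A_\sigma}(k,k).
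\]
The first factor is nonzero in degree $2m$. So $\Ext^i_{A_\sigma}(k,k)=0$ for $i>0$. If $j\geq1$ were minimal with $\upH^{-j}(A_\sigma)\neq0$, then $\Ext^{j+1}_{A_\sigma}(k,k)$ would be the dual of that space. Hence $A_\sigma=k$.
\end{proof}

Propositions \ref{old}, \ref{red} and \ref{new} cover every point of $\Loc$. This completes the induction.

\begin{cor}\label{AO}
We have $\cA=\cO$, so $\Phi$ is fully faithful.
\end{cor}

\subsection{Equivalence}

\begin{proof}[Proof of Theorem \ref{main} for $G=\PGL(2)$]
An object right orthogonal to $\Phi(\Perf(\Loc))$ and to $\fE$ is locally constant and cuspidal, hence zero. So these compact objects generate $\cC$.

\emph{Step 1: $\LL$ is fully faithful on compact objects.} Let $F,F'$ be compact, and let $K$ be the cone of $\Phi\LL F'\to F'$. We need $\Hom(K,F)=0$. By Corollary \ref{AO}, $\LL K=0$. So $K$ is locally constant and supported on the reducible locus. It is therefore built by colimits from shifts of $\Kos^\vee\star K$. Finally
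\[
\Hom(\Kos^\vee\star K,F)=\Hom(K,\Kos\star F)=0
\]
by Propositions \ref{generate} and \ref{eis}(5).

\emph{Step 2: $\LL$ takes compact objects to coherent complexes.} The objects $\AL_I\pi_S^!F_0$, with $F_0\in\cC_\vn$ compact, are compact and supported on $\Delta_S$. By \eqref{zero}, their right orthogonal is away from $\Delta_S$. So they generate all objects supported on $\Delta_S$. By Lemma \ref{level} and Theorem \ref{glc}, $\LL'$ takes compact objects supported on $\Delta_S$ to coherent complexes.

Let $F\in\fE$. Then $\LL'(F)$ is supported on $Z$ and complete along $Z_0$. Moreover $\LL'(F)\otimes\cO/\cJ=\LL'((\cO/\cJ)\star F)$ is coherent, by the previous paragraph. Lemma \ref{complete} shows that $\LL'(F)$ is coherent. The same holds for all twists of $F$ by line bundles. Since $\mu$ is projective, $\LL(F)$ is coherent.

\emph{Step 3: the image.} By Proposition \ref{eis}(1)--(3) and the first two steps, $\LL(Q_d)$ satisfies the hypotheses of Corollary \ref{recognize}. So it is a shift of $i_*\cO(w)$. By Proposition \ref{eis}(1), every $w$ occurs as $d$ varies.

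The ind-extension of $\LL$ from compact objects is thus a fully faithful, $\Perf(\Loc)$-linear functor $\cC\to\IndCoh(\Loc)$. It takes $\Wh$ to $\cO$. Its image is generated by $\Perf(\Loc)$ and the sheaves $i_*\cO(w)$, so it is $\IndCoh_\cN(\Loc)$ by Lemma \ref{specgen}.
\end{proof}

\subsection{The case $G=\SL(2)$}\label{s:sl2}

A $\PGL(2)$-local system need not lift to $\SL(2)$ with unipotent local monodromy. So we need a twisted form of the preceding results. In the next two paragraphs $S$ may be empty.

\subsubsection{Twisting}
Fix $x_0\in X^\circ$. Let $\Bun^\sharp\to\Bun$ be the $\mu_2$-gerbe of lifts of the fiber at $x_0$ to $\SL(2)$. The action of $\mu_2$ splits its nilpotent sheaves as $\cC^+\oplus\cC^-$, with $\cC^+=\cC$. Define $\Loc^\kappa$ by replacing $1$ with $\kappa$ in \eqref{rel}. It classifies local systems with an additional central monodromy $\kappa$ at $x_0$.

Modifications away from $x_0$ do not change the fiber there, so they lift to $\Bun^\sharp$. On a coordinate disc around $x_0$, a modification of length $j$ at $z$ has a second lift, defined also for $z=0$. It identifies determinants by the $j$th power of the local equation of $z$. The two lifts differ by the torsor of square roots of $z^j$, compatibly with composition. So on $\cC^\kappa$ the two families of Hecke functors differ by the central monodromy $\kappa$.

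The singular support estimate in \cite{NY2} is local for the smooth topology, so it applies on the gerbe. Gluing the two families along the punctured disc gives Theorem \ref{action} for $\cC^\kappa$ and $\Loc^\kappa$.

The stacks $Y_\cL$ are contractible, so they lift to $\Bun^\sharp$. This defines $W_D$, $\Phi$, $\LL$ and $\cK^\kappa$. The sheaf $R_d(F)$ now lives on a gerbe over $\Sym^dX$, which is canonically trivial on divisors avoiding $x_0$.

\subsubsection{Taking invariants}
Let $\Gamma=\upH^1(X,\mu_2)$. It acts on $\Loc^\kappa$ by twisting local systems. By \eqref{rel}, the quotient $(\Loc^+\sqcup\Loc^-)/\Gamma$ is a gerbe over $\Loc_{\PGL(2)}(X,S)$ for the center of $\SL(2)$.

Each $\gamma\in\Gamma$ gives a character sheaf of order dividing two on the Picard scheme. Its pullback by the determinant descends to a local system $\chi_\gamma$ on $\Bun^\sharp$, and $\Gamma$ acts on sheaves by tensoring with these. On the space of modifications of length $j$ at $x$, the two pullbacks of $\chi_\gamma$ differ by $\gamma_x^{\otimes j}$. This identification is multiplicative in $\gamma$ and compatible with composition of modifications. Hence the spectral action is $\Gamma$-equivariant.

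The $\chi_\gamma$ define a finite Galois cover of $\Bun^\sharp$, and $\Gamma$-equivariant objects are sheaves on this cover. Over the component containing $W$, the cover is the stack $\Bun^{\omega(S)}$ of parabolic bundles with determinant $\omega(S)$. The map $q_S$ on $Y_\cO$ lifts to it. So $W$ is equivariant, and $\Phi$ and $\LL$ are equivariant functors.

Take $\Gamma$-invariants, and keep the part where the center of the dual $\SL(2)$ acts trivially. Then $\Phi$ becomes the functor
\[
\QCoh(\Loc_{\PGL(2)}(X,S))\to\Sh_\cN(\Bun^{\omega(S)})
\]
given by acting on the Whittaker sheaf. For $S=\vn$ it is fully faithful, by Theorem \ref{glc} for $\SL(2)$. The cone of its unit map pulls back to $\cK^+_\vn$ and $\cK^-_\vn$. Thus $\cK^-_\vn=0$.

\begin{prop}\label{odd}
The functor $\Phi:\QCoh(\Loc^-)\to\cC^-$ is an equivalence.
\end{prop}

\begin{proof}
No rank one local system has exactly one nontrivial local monodromy. So every point of $\Loc^-$ is irreducible, and $\Loc^-$ is smooth.

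Over a point $B\Gm$ of $\Pic^d$, the gerbe is given by the connected double cover of $\Gm$. It carries no nonzero sheaf on which $\mu_2$ acts by the sign. Hence all constant terms vanish on $\cC^-$, and the proof of Proposition \ref{kernel} shows that $\LL$ is conservative.

It remains to show $\cK^-_S=0$. We use induction on $n$, starting from $\cK^-_\vn=0$. Propositions \ref{exact}, \ref{surj} and \ref{bound} and the irreducible case of Proposition \ref{old} use only Theorem \ref{action}, Lemmas \ref{whit} and \ref{smooth}, and the Fourier transform. They therefore hold on the gerbe with the same proofs.

The proof of Proposition \ref{new} used the trivial local system once, as a point over which $\cK$ is known to vanish. If $g\geq1$ or $n\geq4$, we use instead a point where some $u_s=1$. Such a point exists because $-1$ is both a commutator and a product of three unipotent matrices.

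If $(g,n)=(0,3)$, then $\Loc^-$ has one point \cite[\S4.1]{NY1}, and we need only $\upH^0(\mu_*\cA)\neq0$. The sign local system on an open point of $\Bun^\sharp$ shows that $\cC^-\neq0$. Since $\LL$ is conservative, the unit of $\cA$ is nonzero. If $g=0$ and $n\leq2$, then $\Loc^-$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $G=\SL(2)$]
By \eqref{eq1} and Proposition \ref{odd}, the ind-extension of $\LL$ from compact objects is a $\Gamma$-equivariant equivalence
\[
\cC^+\oplus\cC^-\simeq\IndCoh_\cN(\Loc^+\sqcup\Loc^-).
\]
Taking invariants as above gives $\Sh_\cN(\Bun^{\omega(S)})\simeq\IndCoh_\cN(\Loc_{\PGL(2)}(X,S))$. The invertible operator $\prod_sJ_s^{-1}$ changes the determinant from $\omega(S)$ to $\omega$ and commutes with the spectral action. A theta characteristic identifies $\Bun^\omega$ with $\Bun_{\SL(2)}(X,S)$. This proves \eqref{eq2}.
\end{proof}

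\begin{thebibliography}{GLC}

\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[A]{A} D. Arinkin, \emph{Orthogonality of natural sheaves on moduli stacks of $\SL(2)$-bundles with connections on $\PP^1$ minus 4 points}, Selecta Math. 7 (2001).

\bibitem[AG]{AG} D. Arinkin, D. Gaitsgory, \emph{Singular support of coherent sheaves and the geometric Langlands conjecture}, Selecta Math. 21 (2015).

\bibitem[GLC]{GLC} D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F{\ae}rgeman, D. Gaitsgory, K. Lin, S. Raskin, N. Rozenblyum (in varying combinations), \emph{Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem[AB]{AB} S. Arkhipov, R. Bezrukavnikov, \emph{Perverse sheaves on affine flags and Langlands dual group}, Israel J. Math. 170 (2009).

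\bibitem[BKV]{BKV} D. Baraglia, M. Kamgarpour, R. Varma, \emph{Complete integrability of the parahoric Hitchin system}, Int. Math. Res. Not. (2019).

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BN]{BN} D. Ben-Zvi, D. Nadler, \emph{Betti geometric Langlands}, Proc. Sympos. Pure Math. 97.2 (2018).

\bibitem[B]{B} R. Bezrukavnikov, \emph{On two geometric realizations of an affine Hecke algebra}, Publ. Math. IH\'ES 123 (2016).

\bibitem[D]{D} V. Drinfeld, \emph{Two-dimensional $l$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on $\mathrm{GL}(2)$}, Amer. J. Math. 105 (1983).

\bibitem[F]{F} J. F{\ae}rgeman, \emph{Motivic realization of rigid $G$-local systems on curves and tamely ramified geometric Langlands}, arXiv:2405.18268.

\bibitem[FR]{FR} J. F{\ae}rgeman, S. Raskin, \emph{Non-vanishing of geometric Whittaker coefficients for reductive groups}, J. Amer. Math. Soc. (2025).

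\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[H]{H} J. Heinloth, \emph{Coherent sheaves with parabolic structure and construction of Hecke eigensheaves for some ramified local systems}, Ann. Inst. Fourier 54 (2004).

\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Grundlehren 292, Springer, 1990.

\bibitem[La]{La} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. 54 (1987).

\bibitem[Ly]{Ly} S. Lysenko, \emph{Local geometrized Rankin--Selberg method for $\mathrm{GL}(n)$}, Duke Math. J. 111 (2002).

\bibitem[NT]{NT} D. Nadler, J. Taylor, \emph{The Whittaker functional is a shifted microstalk}, Transform. Groups.

\bibitem[NY1]{NY1} D. Nadler, Z. Yun, \emph{Geometric Langlands correspondence for $\SL(2)$, $\PGL(2)$ over the pair of pants}, Compos. Math. 155 (2019), arXiv:1610.08398.

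\bibitem[NY2]{NY2} D. Nadler, Z. Yun, \emph{Spectral action in Betti geometric Langlands}, Israel J. Math. 232 (2019), arXiv:1611.04078.

\bibitem[NY3]{NY3} D. Nadler, Z. Yun, \emph{Automorphic gluing functor in Betti geometric Langlands}, arXiv:2105.12318.

\bibitem[Na]{Na} T. Nam, \emph{Iwahori fundamental local equivalence}, arXiv:2608.04207.

\bibitem[O]{O} OpenAI, \emph{Tame Hecke eigensheaves with several marked points}, preprint, October 2026, github.com/openai/math.

\bibitem[U]{U} N. uit de Bos, \emph{An explicit geometric Langlands correspondence for the projective line minus four points}, arXiv:1906.03240.

\end{thebibliography}

\end{document}
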